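# The corona theorem fails for the noncommutative analytic Toeplitz algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak L_d$ be the noncommutative analytic Toeplitz algebra on $d\ge2$ generators. We show that the unit ball is not dense in its character space. In fact a single character has norm one on every nonzero weakly closed ideal, and a single homomorphism maps every such ideal onto $\mathfrak L_\infty$. The two-sided Bézout equation can be unsolvable even when it is solvable at all matrix points with uniform bounds. We also show that the corona theorem fails on the free ball of every matrix pencil in at least two variables. The proofs rest on Kribs's observation that $h\mapsto h(L_1)L_2$ embeds $H^2$ isometrically in $\mathfrak L_d$.

## 1. The problem and the results

Let $\mathcal F_d$, $1\le d\le\infty$, be the Hilbert space whose orthonormal basis consists of the words in $d$ letters $z_1,z_2,\dots$. The empty word is $1$. For words $v,w$ put $L_wv=wv$ and $R_wv=vw$, and let $L_i=L_{z_i}$, $R_i=R_{z_i}$. The algebra $\mathfrak L_d$ is the closed span of the $L_w$ in the weak operator topology (WOT). Thus $\mathfrak L_1=H^\infty$. Ideals are two-sided unless stated otherwise.

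Let $\mathfrak B_d(n)$ be the set of $d$-tuples $X$ of $n\times n$ matrices with $\|\sum X_iX_i^*\|<1$. Each $B\in\mathfrak L_d$ can be evaluated there:
$$B(X)=\sum_{m\ge0}\sum_{|w|=m}\langle B1,w\rangle X^w .$$
This embeds $\mathfrak B_d(n)$ in the compact space $\operatorname{Rep}_n(\mathfrak L_d)$ of unital completely contractive homomorphisms into $M_n$, with the topology of pointwise convergence. For $n=1$ it embeds the Euclidean ball $\mathbb B_d$ in the character space.

> **Corona problem.** Is $\mathbb B_d$ dense in the character space of $\mathfrak L_d$? More generally, is $\mathfrak B_d(n)$ dense in $\operatorname{Rep}_n(\mathfrak L_d)$?

### Previous results

For $d=n=1$ the answer is yes, by Carleson's theorem [C]. For finite $d\ge2$ the following is known.

* Davidson and Pitts [DP2] showed that $\operatorname{Rep}_n(\mathfrak L_d)$ fibres over the closed matrix ball, with one-point fibres over the open ball.
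* The quotient of $\mathfrak L_d$ by its WOT-closed commutator ideal is the multiplier algebra of the Drury–Arveson space [DP3, AP]. Costea, Sawyer and Wick [CSW] proved the corona theorem for that algebra. So the closure of $\mathbb B_d$ consists exactly of the characters that vanish on the WOT-closed commutator ideal. This leaves open whether there are any others.
* The one-sided free corona theorem is true. Agler and McCarthy [AM] proved that if $\sum_{i=1}^m G_i(X)^*G_i(X)\ge\delta I$ at all matrix points, with $\delta>0$, then the $G_i$ generate the whole algebra as a left ideal. Their result covers all the pencil balls defined below.
* Representations for other operator balls are studied in [SS]. Scherer, Shalit, Shamovich and Suryawanshi [SSSS] recently showed that the one-point fibre theorem can fail outside the row-ball setting. An extra representation over an interior point of a ball obstructs density. By [DP2], this obstruction cannot occur for $\mathfrak L_d$.

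To my knowledge, the corona problem for $\mathfrak L_d$ has not been settled for any $d\ge2$.

### New results

For $B\in\mathfrak L_d$ put
$$N(B)=\sup_n\ \sup_{X\in\mathfrak B_d(n)}\Big(\tfrac1n\operatorname{Tr}B(X)B(X)^*\Big)^{1/2}.$$

**Theorem A.** *Let $2\le d\le\infty$. There is a unital completely contractive homomorphism $\Pi:\mathfrak L_d\to\mathfrak L_\infty$ with the following property. For every nonzero WOT-closed ideal $\mathfrak I$, every $F\in\mathfrak L_\infty$ and every $\varepsilon>0$, there is $B\in\mathfrak I$ with*
$$\Pi(B)=F,\qquad \|B\|=\|F\|,\qquad N(B)<\varepsilon .$$

**Corollary B.** *Let $2\le d\le\infty$.*

1. *For every $n$, $\mathfrak B_d(n)$ is not dense in $\operatorname{Rep}_n(\mathfrak L_d)$. The complement of its closure contains a homeomorphic copy of $\operatorname{Rep}_n(\mathfrak L_\infty)$.*
2. *Some character $\chi$ has norm one on every nonzero WOT-closed ideal. Hence the norm-closed commutator ideal contains no nonzero WOT-closed ideal.*
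3. *For every $m$ there is $G\in\ker\chi$, with $\|G\|\le2$, such that $G(X)=I$ whenever $X$ has size at most $m$, and such that at every matrix point $X$ of any size the equation*
$$A_1G(X)C_1+A_2G(X)C_2=I$$
*has a solution with $\|A_i\|\le2$ and $\|C_i\|\le1$.*

The function $G$ in (3) generates a proper ideal. So the Agler–McCarthy theorem has no two-sided analogue, even for one function.

Next let $d<\infty$, and let $Q(z)=\sum z_iQ_i$ be an injective linear map from $\mathbb C^d$ to the $p\times q$ matrices. The *pencil ball* $\mathbb D_Q$ is the set of matrix tuples $X$ for which $Q(X)=\sum X_i\otimes Q_i$ has norm less than one. Let $H^\infty(\mathbb D_Q)$ be the algebra of bounded nc functions on it, that is, bounded size-preserving functions that respect direct sums and similarities. The row pencil gives $\mathfrak L_d$ [SSS, Theorem 3.1]. Other examples are the column ball, the free polydisc and the rectangular matrix balls.

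**Theorem C.** *If $d\ge2$, there are a linear function $x$, a function $G\in H^\infty(\mathbb D_Q)$ and a character $\chi$ such that*
$$\|G(X)\|\le\|I-x(X)\|\quad(X\in\mathbb D_Q),\qquad \chi(x)=1,\qquad \chi(G)\ne0 .$$
*Consequently the scalar points are dense in the character space of $H^\infty(\mathbb D_Q)$ if and only if $d=1$.*

Theorem C treats all pencils. I claim no priority for non-density on any particular ball covered by the example in [SSSS].

### The idea

In the proof of [K, Theorem 2.6], Kribs observes that $h\mapsto h(L_1)L_2$ is an isometry from $H^2$ into $\mathfrak L_d$ that takes weak convergence to WOT convergence. He uses this to factor $L_2$.

We apply it to normalized Szegő kernels at points tending to the circle. The weak convergence makes certain compressions asymptotically multiplicative. The isometry supplies bounded functions that distinguish the limit from all point evaluations. Section 3 shows this mechanism in its simplest form.

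## 2. Preliminaries

From now on $d\ge2$. Write $a=z_1$, $b=z_2$, and $\xi w=R_w\xi$ for a vector $\xi$ and a word $w$. The ranges of $R_v$ and $R_w$ are orthogonal unless one word is a suffix of the other. Inner products are linear in the first variable.

We use the following standard facts, valid for $d\le\infty$.

* **(F1)** $\mathfrak L_d$ is the commutant of the $R_w$, so $F\in\mathfrak L_d$ is determined by $F1$. There are polynomials $P_n$, with the same constant term as $F$, such that $\|P_n\|\le\|F\|$ and $P_n1\to F1$. One takes Cesàro means and sets the variables beyond the $n$th equal to zero [DP1].
* **(F2)** Evaluation at $X\in\mathfrak B_d(n)$ is a WOT-continuous completely contractive homomorphism. If $W_1,W_2,\dots$ are isometries with orthogonal ranges, then $\|P(W)\|\le\|P(L)\|$ for every polynomial $P$ [P1, P2, DP1].
* **(F3)** A WOT-closed ideal $\mathfrak I$ equals $\{B\in\mathfrak L_d:B1\in\overline{\mathfrak I1}\}$ [DP2, Theorem 2.1].

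The next lemma is a classical peak-function construction.

**Lemma 1.** *There are $r_j\in(0,1)$ with $r_j\to1$, and functions $f_j$ in the disc algebra, such that $\sum_j|f_j|\le1$ on $\overline{\mathbb D}$ and $0<f_j(r_j)\to1$.*

*Proof.* Put $c_j=1-2^{-j}$ and
$$f_j(z)=c_j\Big(\frac{1+z}2\Big)^{n_j}\Big(\frac{1-z}2\Big)^{t_j}.$$
Suppose that $s=\sum_{i<j}|f_i|$ satisfies $\max s<1$ and $s(1)=0$. Choose the integer $n_j$ so that $|(1+z)/2|^{n_j}<1-\max s$ on the compact set $\{s\ge2^{-j}\}$. Choose $r_j\in(c_j,1)$ with $((1+r_j)/2)^{n_j}>c_j$. Finally choose $t_j>0$ with $((1-r_j)/2)^{t_j}>c_j$. Then $s+|f_j|<1$, $f_j(1)=0$ and $f_j(r_j)>c_j^3$. ∎

Fix these $r_j,f_j$ and a free ultrafilter $\mathcal U$ on $\mathbb N$. For a contraction $A$, the matrix-valued von Neumann inequality shows that the row and the column with entries $f_j(A)$ are contractions. So for any bounded sequence of operators $B_j$,
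$$\Big\|\sum_jf_j(A)B_jf_j(A)\Big\|\le\sup_j\|B_j\|, \tag{1}$$
and the series converges strongly.

Put
$$\rho_j=\sqrt{1-r_j^2},\qquad \kappa_j(z)=\frac{\rho_j}{1-r_jz}.$$
Then $\|\kappa_j\|_{H^2}=1$ and $\kappa_j(r_j)=1/\rho_j$.

**Lemma 2** (after Kribs). *The operators $V_j=\kappa_j(L_a)L_b$ and $\kappa_j(R_a)R_b$ are isometries, and $V_j^*\to0$ strongly.*

*Proof.* The isometries $L_a^nL_b$, $n\ge0$, have orthogonal ranges, and so do the $R_a^nR_b$. This gives the first claim. For the second, $\|V_j^*w\|\le\rho_j$ for every word $w$. ∎

## 3. A short counterexample

Define $X_j\in\mathfrak B_d(2)$ by
$$X_{j,1}=\begin{pmatrix}r_j&0\\0&0\end{pmatrix},\qquad X_{j,2}=\frac12\begin{pmatrix}0&\rho_j\\1&0\end{pmatrix},$$
with all other coordinates zero. The entry $(X_j^w)_{12}$ vanishes unless
$$w=a^{n_0}b\,(ba^{n_1}b)\cdots(ba^{n_m}b),$$
and then it equals $2^{-2m-1}\prod_{l=0}^m\rho_jr_j^{n_l}$.

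These entries are at most $\rho_j$, and the sum of their squares is $4/15$. So the vectors $((X_j^w)_{12})_w$ tend weakly to zero in $\ell^2$. Every $B\in\mathfrak L_d$ has square-summable coefficients, so $B(X_j)_{12}\to0$. It follows that
$$\chi(B)=\lim_{\mathcal U}B(X_j)_{11}$$
is a character, and $\chi(L_a)=1$.

Now let
$$G_j=V_j(I-L_a)L_b,\qquad G=\sum_jf_j(L_a)G_jf_j(L_a).$$
By (1) and Lemma 2, $G\in\mathfrak L_d$ and $|G(\lambda)|\le|1-\lambda_1|$ on $\mathbb B_d$. On the other hand $G_j(X_j)_{11}=1/4$, so by Lemma 1
$$G(X_j)_{11}=\sum_if_i(r_j)^2\,G_i(X_j)_{11}\longrightarrow\tfrac14 .$$
Thus $\chi$ annihilates both $I-L_a$ and $\frac14I-G$, although
$$|1-\lambda_1|+|\tfrac14-G(\lambda)|\ge\tfrac14\qquad(\lambda\in\mathbb B_d).$$
Hence $\chi$ is not in the closure of $\mathbb B_d$.

## 4. Every WOT-closed ideal almost contains a word

**Lemma 3.** *Let $\mathfrak I\ne0$ be a WOT-closed ideal and let $\varepsilon>0$. There are an isometry $H\in\mathfrak I$ and a word $w$ with $\|H1-w\|<\varepsilon$.*

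*Proof.* The space $\mathcal M=\overline{\mathfrak I1}$ is nonzero and invariant under every $R_w$. Let $c=\inf_v\operatorname{dist}(v,\mathcal M)$, the infimum being over words. Then $c<1$.

*Step 1: $c=0$.* Let $c'>c$ and $\delta>0$. Choose a word $v$ and $A\in L_v+\mathfrak I$ with $\|A1\|<c'$. Let $\theta=\sum_{|s|\le n}\theta_ss$ be a truncation of $A1$ with $\|A\|\,\|A1-\theta\|<\delta$. Put $q=ba^n$.

None of the words $qs$, $|s|\le n$, is a proper suffix of another, because its initial $b$ would have to occupy one of the positions $2,\dots,n+1$. Hence
$$\|AL_q\theta\|=\Big\|\sum_s\theta_sR_{qs}A1\Big\|=\|\theta\|\,\|A1\|\le c'^2 .$$
Since $AL_qA\in L_{vqv}+\mathfrak I$, we get $c\le\|AL_qA1\|\le c'^2+\delta$. Thus $c\le c^2$, and so $c=0$.

*Step 2.* Choose a word $v$ with $\operatorname{dist}(v,\mathcal M)<\min(1,\varepsilon/2)$, and let $\eta=P_{\mathcal M}v\neq0$. If $|s|>|v|$, then $\eta s\in\mathcal M$, and therefore
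$$\langle\eta s,\eta\rangle=\langle\eta s,v\rangle=0. \tag{2}$$

Let $q=ba^{|v|}$ and $s\ne1$. Then $\langle\eta qs,\eta q\rangle=0$ unless $qs=s'q$ for some word $s'$. In that case $|s'|>|v|$, and the inner product equals $\langle\eta s',\eta\rangle=0$ by (2). Cancelling common suffixes, we see that the vectors $\eta qs$ are pairwise orthogonal as $s$ ranges over all words.

So $Hs=\eta qs/\|\eta\|$ defines an isometry commuting with every $R_w$. By (F1) and (F3), $H\in\mathfrak I$. Finally, $\|H1-vq\|\le2\|v-\eta\|<\varepsilon$. ∎

Fix words $g_j$ such that $g_j$ contains, as a block of consecutive letters, every word of length $j$ in the first $\min(d,j+1)$ letters. These words do not depend on any ideal. They have two properties.

First, every nonzero WOT-closed ideal $\mathfrak I$ contains isometries $H_j$ with
$$\varepsilon_j:=\|H_j1-g_j\|\to0. \tag{3}$$
Indeed, take $H,w$ as in Lemma 3. For all large $j$ we can write $g_j=swt$, and then $L_sHL_t$ is an isometry in $\mathfrak I$ with $\|L_sHL_t1-g_j\|<\varepsilon$.

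Second,
$$N(L_{g_j})\le2^{-j/2}. \tag{4}$$
Indeed, $\sum_{|v|=j}X^v(X^v)^*\le I$ for $X\in\mathfrak B_d(n)$. So one of the $2^j$ words $v$ of length $j$ in $a,b$ satisfies $\frac1n\operatorname{Tr}X^v(X^v)^*\le2^{-j}$. The matrix $X^{g_j}$ is $X^v$ multiplied on both sides by contractions.

## 5. A homomorphism into $\mathfrak L_\infty$

For $i,j\ge1$ put $p_i=ba^ib$ and $w_{j,i}=p_ig_jg_jp_i$. Define
$$k_j=\rho_j\sum_{n\ge0}r_j^na^n,\qquad V_{j,i}=\kappa_j(L_a)L_{w_{j,i}},\qquad T_{j,i}=\kappa_j(R_a)R_{w_{j,i}} .$$

Fix $j$. By Lemma 2 and the form of the $p_i$, each of the families $(V_{j,i})_i$ and $(T_{j,i})_i$ consists of isometries with orthogonal ranges. The unit vector $k_j$ is orthogonal to all these ranges. Also $T_{j,i}$ commutes with $\mathfrak L_d$, and $V_{j,i}k_j=T_{j,i}k_j$. Therefore
$$U_j(z_{i_1}\cdots z_{i_m})=V_{j,i_1}\cdots V_{j,i_m}k_j=T_{j,i_m}\cdots T_{j,i_1}k_j$$
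defines an isometry $U_j:\mathcal F_\infty\to\mathcal F_d$ with $U_j1=k_j$. It satisfies
$$T_{j,i}U_j=U_jR_i,\qquad T_{j,i}^*U_j=U_jR_i^*,\qquad L_a^*U_j=r_jU_j. \tag{5}$$
The first two identities are immediate on basis vectors. The third holds because $L_a^*\kappa_j(L_a)=r_j\kappa_j(L_a)+\rho_jL_a^*$, while $L_a^*$ annihilates $1$ and the range of $L_b$.

For $B\in\mathfrak L_d$ let $\pi_j(B)=U_j^*BU_j$. By (5) this operator commutes with every $R_i$, so it belongs to $\mathfrak L_\infty$. Define
$$\pi(B)=\text{WOT-}\lim_{\mathcal U}\pi_j(B).$$
The map $\pi:\mathfrak L_d\to\mathfrak L_\infty$ is unital and completely contractive, and $\pi(L_a)=I$.

**Proposition 4.** *The map $\pi$ is multiplicative.*

*Proof.* Let $E_j=I-U_jU_j^*$. We first show that for every $B\in\mathfrak L_d$ and every word $u\in\mathcal F_\infty$,
$$\|E_jB^*U_ju\|\le|u|\,\|V_j^*B1\|. \tag{6}$$

For a word $v$ we have $B^*v=\sum_{v=st}\langle s,B1\rangle t$. By linearity and continuity, for every vector $\xi$ and word $w$,
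$$B^*(\xi w)=(B^*\xi)w+\sum_{w=st,\ s\ne1}\langle\xi s,B1\rangle\,t. \tag{7}$$
Apply this with $w=a^n$, multiply by $\rho_jr_j^n$ and sum. The series converge absolutely, and we obtain
$$B^*\kappa_j(R_a)\xi=\kappa_j(R_a)B^*\xi+\Big(\sum_{l\ge1}r_j^l\langle\xi a^l,B1\rangle\Big)k_j. \tag{8}$$
Taking $\xi=1$ shows that $B^*k_j\in\mathbb Ck_j$. This is (6) for $u=1$.

Now let $\xi=U_ju$, so that $U_j(uz_i)=T_{j,i}\xi$. By (7) and (8),
$$B^*T_{j,i}\xi\in T_{j,i}B^*\xi+e+\mathbb Ck_j,\qquad e=\sum_{\substack{w_{j,i}=st\\ s,t\ne1}}\langle\xi s,B1\rangle\,L_tk_j .$$
The words $t$ in this sum are distinct and end in $b$, so the vectors $L_tk_j$ are orthonormal.

The vectors $\xi s$ are also orthonormal. Indeed, all words in the support of $\xi$ contain the same number $M$ of letters $b$, and each $s$ begins with $b$. So $s$ can be recovered from any word in the support of $\xi s$ by reading from the $(M+1)$st $b$ onward.

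Each $\xi s$ lies in the range of $V_j$. Bessel's inequality therefore gives $\|e\|\le\|V_j^*B1\|$. Since $E_j$ commutes with $T_{j,i}$ and annihilates $k_j$, (6) follows by induction on $|u|$.

By (6) and Lemma 2, for $B,C\in\mathfrak L_d$ and words $u,u'$,
$$\big\langle(\pi_j(BC)-\pi_j(B)\pi_j(C))u',u\big\rangle=\langle CU_ju',E_jB^*U_ju\rangle\to0 .$$
The vectors $\pi_j(B)^*u$ lie in the finite-dimensional span of the suffixes of $u$. So they converge in norm along $\mathcal U$ to $\pi(B)^*u$. Hence
$$\lim_{\mathcal U}\langle\pi_j(B)\pi_j(C)u',u\rangle=\langle\pi(B)\pi(C)u',u\rangle,$$
and $\pi(BC)=\pi(B)\pi(C)$. ∎

**Lemma 5.** *Let $(B_j)$ be a bounded sequence in $\mathfrak L_d$, and let $B=\sum_jf_j(L_a)B_jf_j(L_a)$. Then $\|\pi_j(B)-\pi_j(B_j)\|\to0$.*

*Proof.* Write $B=\mathsf R\operatorname{diag}(B_j)\mathsf C$, where $\mathsf R$ and $\mathsf C$ are the contractive row and column with entries $f_j(L_a)$. Let $J_j$ be the inclusion of the $j$th summand. By (5),
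$$(J_jU_j)^*\mathsf CU_j=(J_jU_j)^*\mathsf R^*U_j=f_j(r_j)I .$$
So both $\mathsf CU_j$ and $\mathsf R^*U_j$ are within $(2-2f_j(r_j))^{1/2}$ of the isometry $J_jU_j$. The claim follows from $f_j(r_j)\to1$. ∎

**Proposition 6.** *Let $\mathfrak I\neq0$ be a WOT-closed ideal, $F\in\mathfrak L_\infty$ and $\varepsilon>0$. There is $B\in\mathfrak L_d$ with $\pi(B)=F$ and $\|B\|\le\|F\|$. If $F$ has zero constant term, we can also arrange that $B\in\mathfrak I$ and $N(B)<\varepsilon$.*

*Proof.* Take $H_j\in\mathfrak I$ as in (3), and put
$$W_{j,i}=\kappa_j(L_a)L_{p_i}L_{g_j}H_jL_{p_i}\in\mathfrak I .$$
For fixed $j$ these are isometries with orthogonal ranges.

For a word $u=z_{i_1}\cdots z_{i_m}$ we have $L_{p_i}U_ju=S1$, where
$$S=T_{j,i_m}\cdots T_{j,i_1}\kappa_j(R_a)R_{p_i}$$
is an isometry commuting with $\mathfrak L_d$. Hence
$$\|(W_{j,i}-V_{j,i})U_ju\|=\|(H_j-L_{g_j})S1\|=\varepsilon_j .$$
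Write $W_{j,u}=W_{j,i_1}\cdots W_{j,i_m}$. By induction, $\|W_{j,u}k_j-U_ju\|\le|u|\varepsilon_j$. Also $N(W_{j,u})\le2^{-j/2}$ for $u\ne1$, by (4) and the inequality $N(ABC)\le\|A\|N(B)\|C\|$.

For a polynomial $P=\sum c_uL_u\in\mathfrak L_\infty$, put $P(W_j)=\sum c_uW_{j,u}$ and $\gamma(P)=\sum|u||c_u|$. By (F2) and the estimates above,
$$\|P(W_j)\|\le\|P\|,\qquad \|\pi_j(P(W_j))1-P1\|\le\gamma(P)\varepsilon_j .$$
If $P$ has zero constant term, then also $P(W_j)\in\mathfrak I$ and $N(P(W_j))\le\gamma(P)2^{-j/2}$.

Choose polynomials $P_n$ for $F$ as in (F1). Let $n(j)\to\infty$ so slowly that $\gamma(P_{n(j)})\varepsilon_j\to0$ and $\gamma(P_{n(j)})\le j$ for all large $j$. Take $j_0$ so large that the latter bound holds for $j\ge j_0$ and $\sum_{j\ge j_0}j2^{-j/2}<\varepsilon$. Put
$$B=\sum_{j\ge j_0}f_j(L_a)\,P_{n(j)}(W_j)\,f_j(L_a).$$
By (1), $\|B\|\le\|F\|$. By Lemma 5, $\pi(B)1=F1$, so $\pi(B)=F$.

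Suppose that $F$ has zero constant term. Then every summand lies in $\mathfrak I$, so $B\in\mathfrak I$. Evaluating term by term gives $N(B)\le\sum_{j\ge j_0}j2^{-j/2}<\varepsilon$. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Write $\pi^{(d)}$ for the homomorphism of Section 5, and let $\Pi=\pi^{(\infty)}\circ\pi^{(d)}$.

Given $F$, Proposition 6 provides $F'\in\mathfrak L_\infty$ with $\pi^{(\infty)}(F')=F$ and $\|F'\|\le\|F\|$. The element $L_aF'$ has zero constant term and the same norm as $F'$. It also has the same image, because $\pi^{(\infty)}(L_a)=I$.

Apply Proposition 6 to $\pi^{(d)}$ and $L_aF'$. This gives $B\in\mathfrak I$ with $\Pi(B)=F$, $N(B)<\varepsilon$ and $\|B\|\le\|F\|$. The norms are equal because $\Pi$ is contractive. ∎

*Proof of Corollary B.* Let $\mathfrak I_n$ be the WOT-closed ideal of elements that vanish at all points of size at most $n$. It is nonzero. For example, it contains the alternating sum of the products of $L_{ab},L_{a^2b},\dots,L_{a^{n^2+1}b}$ in all orders, because any $n^2+1$ matrices of size at most $n$ are linearly dependent.

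(1) The map $\sigma\mapsto\sigma\circ\Pi$ is a continuous injection of the compact space $\operatorname{Rep}_n(\mathfrak L_\infty)$ into $\operatorname{Rep}_n(\mathfrak L_d)$. Choose $B\in\mathfrak I_n$ with $\Pi(B)=I$. Each $\sigma\circ\Pi$ sends $B$ to $I$, while every point in the closure of $\mathfrak B_d(n)$ sends it to $0$.

(2) Put $\chi(B)=\langle\Pi(B)1,1\rangle$ and apply Theorem A with $F=I$. The second assertion follows because $\chi$ vanishes on the norm-closed commutator ideal.

(3) Choose $B\in\mathfrak I_m$ with $\Pi(B)=I$, $\|B\|=1$ and $N(B)<1/4$. Put $G=I-B$. Only the last assertion needs proof.

Let $X$ have size $n$. At most $n/4$ singular values of $B(X)$ exceed $1/2$. So $G(X)$ is bounded below by $1/2$ on a subspace $E$ of dimension at least $3n/4$. Choose $S$ with $\|S\|\le2$ and $SG(X)P_E=P_E$. Let $C_1=P_E$, and let $C_2$ be a partial isometry with initial space $E^\perp$ and range in $E$. With $A_i=C_i^*S$ we get
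$$A_1G(X)C_1+A_2G(X)C_2=C_1^*C_1+C_2^*C_2=I.\qquad∎$$

## 7. Proof of Theorem C

We adapt Section 3. The square-summability of coefficients is replaced by the realization theorem of Agler and McCarthy [AM], which we use in the following form.

> If $f\in H^\infty(\mathbb D_Q)$ and $\|f\|\le1$, there are a Hilbert space $\mathcal E$ and a contraction
> $$\begin{pmatrix}c&\mathsf B\\ \mathsf C&\mathsf D\end{pmatrix}:\mathbb C\oplus(\mathbb C^p\otimes\mathcal E)\to\mathbb C\oplus(\mathbb C^q\otimes\mathcal E)$$
> such that $f(X)=cI+\mathsf B\,Q(X)\,(I-\mathsf D\,Q(X))^{-1}\mathsf C$ for $X\in\mathbb D_Q$.

Here and below, tensor factors equal to the identity are suppressed.

### Step 1: a suitable boundary point

Call $(\zeta,u,v)$ a *norming triple* if $\|Q(\zeta)\|=1$ and $u,v$ are unit vectors with $Q(\zeta)u=v$. Then $Q(\zeta)^*v=u$. Associate to the triple the linear function $x(z)=v^*Q(z)u$.

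We claim that for some norming triple, one of the linear maps
$$z\mapsto v^*Q(z),\qquad z\mapsto Q(z)u \tag{9}$$
has rank at least two.

Suppose not. Then for every triple, $Q(z)u=x(z)v$ and $Q(z)^*v=\overline{x(z)}u$. So for all $z$, the vectors $u$ and $v$ are eigenvectors of $Q(z)^*Q(z)$ and $Q(z)Q(z)^*$ respectively, with eigenvalue $|x(z)|^2$. Triples with different functions $|x|$ therefore have orthogonal $u$'s and orthogonal $v$'s. Hence only finitely many functions $|x_1|,\dots,|x_m|$ occur. Let $u_i,v_i$ be corresponding vectors.

The nonempty closed sets $\{|x_i|=1\}$ cover the connected sphere $\{\|Q(z)\|=1\}$. Since $x_1$ vanishes somewhere on this sphere, $m\ge2$. So two of the sets, say the first two, meet at a point $\zeta$ of the sphere. The functions $x_1,x_2$ are linearly independent, because $|x_1|\neq|x_2|$ and $|x_1(\zeta)|=|x_2(\zeta)|=1$. With $u=(u_1+u_2)/\sqrt2$, the triple $(\zeta,u,Q(\zeta)u)$ is norming, and
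$$Q(z)u=(x_1(z)v_1+x_2(z)v_2)/\sqrt2$$
has rank two. This contradiction proves the claim.

The formula $f^t(X)=f(X^{\mathsf T})^{\mathsf T}$ defines an isometric anti-isomorphism between $H^\infty(\mathbb D_Q)$ and $H^\infty(\mathbb D_{Q^{\mathsf T}})$, and it preserves the conclusion of the theorem. So we may assume that the first map in (9) has rank at least two.

### Step 2: a transverse direction

Put $P=Q(\zeta)$ and $\mathcal N=\ker(I-P^*P)$. There are two cases.

*Case I: the map $z\mapsto Q(z)u_0$ has rank at most one for every $u_0\in\mathcal N$.* Then $Q(z)u_0\in\mathbb CPu_0$ for all $u_0\in\mathcal N$. Since $P$ is injective on $\mathcal N$, it follows that $Q(z)=x(z)P$ on $\mathcal N$. Choose $\eta\in\ker x$ such that $Y=Q(\eta)$ satisfies $Y^*v\ne0$. Then $Y$ vanishes on $\mathcal N$. After scaling $\eta$, we have $Y^*Y\le\frac1{16}(I-P^*P)$. Put $\beta_j=1$.

*Case II: that map has rank at least two for some $u_0\in\mathcal N$.* Replace $u$ by the normalization of $u+su_0$ for a suitable real $s$, and redefine $v=Pu$ and $x$. Both maps in (9) then have rank at least two. Such an $s$ exists because, before normalization, each map has a $2\times2$ minor that is a nonzero polynomial in $s$. Choose $\eta\in\ker x$ such that $Y=Q(\eta)$ satisfies $Y^*v\ne0$, $Yu\ne0$ and $\|Y\|\le\frac14$. Put $\beta_j=\rho_j$.

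In both cases
$$\|Y\|\le\tfrac14,\qquad \beta_j^2\,Y^*Y\le\tfrac1{16}(I-r_j^2P^*P). \tag{10}$$
Define tuples of $2\times2$ matrices by
$$Z_j=\begin{pmatrix}r_j\zeta&\rho_j\eta\\ \beta_j\eta&0\end{pmatrix},\qquad\text{so that}\qquad Q(Z_j)=\begin{pmatrix}r_jP&\rho_jY\\ \beta_jY&0\end{pmatrix}.$$

For a contraction $T$, write $\Delta_T(h)=\|h\|^2-r_j^2\|Th\|^2$, and note that $\Delta_T(h)\ge\rho_j^2\|h\|^2$. From $2\rho_j\|h\|\|g\|\le\frac12\rho_j^2\|h\|^2+2\|g\|^2$ we obtain
$$\|r_jTh+\rho_jg\|^2\le\|h\|^2-\tfrac12\Delta_T(h)+3\|g\|^2. \tag{11}$$
By (10) and (11),
$$\|Q(Z_j)(h_1,h_2)\|^2\le\|h_1\|^2-\tfrac7{16}\Delta_P(h_1)+\tfrac3{16}\|h_2\|^2 .$$
Thus $Z_j\in\mathbb D_Q$.

### Step 3: $f(Z_j)_{12}\to0$ for every $f\in H^\infty(\mathbb D_Q)$

Assume $\|f\|\le1$ and take a realization. Put
$$T=P\mathsf D,\qquad M_j=\rho_j(I-r_jT)^{-1},\qquad K_j=\beta_j\,\mathsf DY\mathsf DM_jY .$$
The realization gives $f(Z_j)_{12}=\mathsf Bh_1$, where
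$$h_1=r_jTh_1+\rho_jYe_j,\qquad h_2=\beta_jY\mathsf Dh_1,\qquad e_j=\mathsf Dh_2+\mathsf C .$$
Here $\mathsf C$ is regarded as a vector. Eliminating $h_1$ and $h_2$ gives
$$f(Z_j)_{12}=\mathsf BM_jYe_j,\qquad e_j=\mathsf C+K_je_j. \tag{12}$$

If $h=M_jg$, then $h=r_jTh+\rho_jg$, and (11) gives $\Delta_T(h)\le6\|g\|^2$. By contractivity of the realization and by (10), every $h$ satisfies
$$|\mathsf Bh|^2\le\|h\|^2-\|Th\|^2\le\Delta_T(h),\qquad \beta_j^2\|Y\mathsf Dh\|^2\le\tfrac1{16}\Delta_T(h).$$
Hence $\|\mathsf BM_j\|\le\sqrt6$ and $\|K_j\|\le\sqrt6/16<\frac12$.

Suppose an operator $W$ satisfies $\|Wh\|^2\le\|h\|^2-\|Th\|^2$ for all $h$. Then $\sum_n\|WT^ng\|^2\le\|g\|^2$. The sequences $(\rho_jr_j^n)_n$ tend weakly to zero in $\ell^2$, so
$$\|WM_jg\|\le\sum_n\rho_jr_j^n\|WT^ng\|\to0 .$$
Taking $W=\mathsf B$ shows that $\mathsf BM_j\to0$ pointwise.

In Case I we may also take $W=Y\mathsf D$, so $K_j\to0$ strongly. In Case II, the operators $\beta_jM_j=(1-r_j^2)(I-r_jT)^{-1}$ converge strongly by the mean ergodic theorem, so again $K_j$ converges strongly. In both cases $e_j=(I-K_j)^{-1}\mathsf C$ converges in norm. Now (12) gives $f(Z_j)_{12}\to0$.

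Consequently $\chi(f)=\lim_{\mathcal U}f(Z_j)_{11}$ is a character. Since $x(Z_j)=\operatorname{diag}(r_j,0)$, we have $\chi(x)=1$.

### Step 4: the function $G$

The unit vector $u'=Y^*v/\|Y^*v\|$ is orthogonal to $u$, because $x(\eta)=0$. Put $y(z)=v^*Q(z)u'$. Then $y(\zeta)=0$ and $y(\eta)>0$.

The row $[\,x(X)\ \ y(X)\,]$ is a compression of $Q(X)$, so $xx^*+yy^*\le I$ on $\mathbb D_Q$. Telescoping gives $\sum_nx^nyy^*x^{*n}\le I$. Hence Kribs's estimate $\|\kappa_j(x)y\|\le1$ holds on $\mathbb D_Q$.

In Case I put $\mu_j=y$.

In Case II put $v'=Yu/\|Yu\|$ and $y'(z)=v'^*Q(z)u$, and let $\mu_j=y'\kappa_j(x)$. Here $v'\perp v$, $y'(\zeta)=0$ and $y'(\eta)>0$. The column version of the argument above gives $\|\mu_j\|\le1$.

In both cases $\|\mu_j\|\le1$, and $\mu_j(Z_j)_{21}$ is a positive number $\tau$ independent of $j$, namely $y(\eta)$ or $y'(\eta)$. Define
$$G_j=\kappa_j(x)\,y\,(1-x)\,\mu_j,\qquad G=\sum_jf_j(x)G_jf_j(x).$$
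By (1), the series converges pointwise to a bounded nc function with $\|G(X)\|\le\|I-x(X)\|$.

Direct multiplication gives $G_j(Z_j)_{11}=y(\eta)\tau$. As in Section 3,
$$G(Z_j)_{11}=\sum_if_i(r_j)^2\,G_i(Z_j)_{11}\longrightarrow y(\eta)\tau ,$$
so $\chi(G)\ne0$.

Every limit $\psi$ of scalar evaluations satisfies $|\psi(G)|\le|1-\psi(x)|$, and $\chi$ does not. For the same reason, $\chi(\cdot)I_n$ is not a limit of evaluations at points of size $n$, for any $n$.

Finally, if $d=1$, then $H^\infty(\mathbb D_Q)$ is $H^\infty$ of a disc, by von Neumann's inequality, and density is Carleson's theorem. ∎

**Scope.** Theorem C uses the finite size of the pencil, and I do not claim it for arbitrary operator-space balls. The constructions are noncommutative in an essential way. They do not decide the commutative corona problems for $H^\infty(\mathbb B_d)$ or for the Drury–Arveson multipliers in infinitely many variables [AHMR, Question 5.9].
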